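# A continuum limit for critically spiked band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rank one $\pm1$ spike is observed in Gaussian noise through a band of width $W$, on a $d$-dimensional torus with $N=L^d$ sites and $d\le3$. The posterior is an Ising spin glass with Kac interaction on the Nishimori line. Let the signal-to-noise ratio be $1+bN^{-1/3}$ and let $W$ be of order $L^{1-d/6}$. We prove that the overlap fields converge to a non-Gaussian array of random distributions. The limit does not depend on the shape of the band, and it satisfies the Dyson–Schwinger equations of the cubic replica field theory proposed for the Nishimori point. No weak coupling assumption is made. Wider bands have the critical window of the fully connected model.

## 1. Introduction

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$ with $d\in\{1,2,3\}$, and let $\Lambda\subset\mathbb T$ be the grid of mesh $1/L$, which has $N=L^d$ sites. A signal $\sigma^0$ is uniform on $\{\pm1\}^\Lambda$. For each unordered pair of distinct sites we observe

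$$
Y_{uv}=\sqrt{s_{uv}}\,\sigma^0_u\sigma^0_v+Z_{uv},\qquad s_{uv}=\frac{\lambda}{W^d}\sum_{z\in\mathbb Z^d}\kappa\Big(\frac{L(u-v+z)}{W}\Big).\tag{1}
$$

The $Z_{uv}$ are independent standard Gaussians. The profile $\kappa$ is a smooth, compactly supported, radial probability density with $\int|x|^2\kappa=2d$.

With flat variances $s_{uv}=\lambda/N$, this is the spiked Wigner model. Its threshold is $\lambda=1$ [9], and its spectral transition takes place on the scale $|\lambda-1|\asymp N^{-1/3}$ [4]. Near-critical questions of this kind motivated the edge CLT of Johnstone, Klochkov, Onatski and Pavlyshyn [16]. We ask what the critical window becomes when the interaction has a geometry. Assume

$$
N^{1/3}(\lambda-1)\to b\in\mathbb R,\qquad N^{1/3}(W/L)^2\to a\in(0,\infty].\tag{2}
$$

Given $Y$, draw independent replicas $\sigma^1,\sigma^2,\dots$ from the posterior. For a pair $e=\{i,j\}$ of distinct indices $i,j\ge0$, put $\sigma^e_u=\sigma^i_u\sigma^j_u$ and define the overlap field

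$$
\phi^e_N(g)=N^{-2/3}\sum_{u\in\Lambda}g(u)\,\sigma^e_u .
$$

**Theorem 1.** *Assume (2).*

*(i) If $a<\infty$, the fields $\phi_N^e$ converge jointly in law in $H^{-2}(\mathbb T)$ to an array $(\phi^e)$. All joint moments against smooth test functions converge. The law of the limit depends only on $d$, $a$ and $b$.*

*(ii) If $a=\infty$, the total overlaps $\phi^e_N(1)$ converge jointly in law and in moments. The limit depends only on $b$, and is also the limit for the spiked Wigner model.*

The next result describes the limit in (i). Let $f$ be a product of variables $\phi^e(g)$ with smooth $g$. Let $\partial^e_x$ be the derivation defined by $\partial_x^e\phi^{e'}(g)=\mathbf 1_{e=e'}g(x)$. If $f$ and the pair $\{i,j\}$ involve only the replicas $0,\dots,m-1$, we set, inside an expectation against $f$,

$$
(\phi^2)^{ij}=\sum_{l<m,\ l\ne i,j}\phi^{il}\phi^{lj}-(m-1)\,\phi^{im}\phi^{mj}.\tag{3}
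$$

Write $A=-a\Delta-b$ and $\phi_\delta=e^{\delta\Delta}\phi$.

**Theorem 2.** *Let $a<\infty$.*

*(i) For every such $f$, every pair $e$ and every smooth $g$,*

$$
\mathbf E[f\,\phi^e(Ag)]=\int g(x)\,\mathbf E[\partial_x^ef]\,dx+\lim_{\delta\downarrow0}\int g(x)\,\mathbf E[f\,(\phi_\delta^2)^e(x)]\,dx .\tag{4}
$$

*(ii) The array is centered, $\mathbf E\,\phi^{01}(g)^2>0$ for every smooth $g\ne0$, and*

$$
\mathbf E[\phi^{01}(1)\phi^{12}(1)\phi^{20}(1)]>0 .
$$

*In particular, the array is not Gaussian.*

Equations (4) are the integration by parts identities for the formal measure $e^{-S}D\phi$, where

$$
S=\int\Big(\frac12\sum_{i<j}\big(a|\nabla\phi^{ij}|^2-b(\phi^{ij})^2\big)-\frac16\operatorname{tr}\phi^3\Big)
$$

and the number of replicas is continued to one. This expression only names the limit. The proofs concern the probability model (1).

### 1.1. Two motivating applications

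*Estimation in critical spiked models.* Model (1) is $\mathbb Z_2$ synchronization from local measurements [2, 12]. Let $\gamma_1\ge\gamma_2\ge\cdots$ be the eigenvalues of $\Gamma=N^{-2/3}\,\mathbf E[\sigma^0(\sigma^0)^\top\mid Y]$. A top eigenvector of $\Gamma$ is the optimal estimate of the direction of the spike.

**Corollary 3.** *Assume (2) with $a<\infty$. Any fixed number of the $\gamma_j$ converge jointly in law. There is a constant $c=c(d,a,b)\in(0,\infty)$ such that*

$$
\sup_{\hat x}\ \frac1N\,\mathbf E\,(\hat x\cdot\sigma^0)^2=(c+o(1))\,N^{-1/3},
$$

*where the supremum is over all unit vectors $\hat x=\hat x(Y)$.*

*Spin glasses in finite dimension.* After the change of variables $\sigma_u\to\sigma_u\sigma^0_u$, the posterior is the Ising model with independent couplings $J_{uv}\sim\mathcal N(s_{uv},s_{uv})$, and $\phi_N^{01}$ is its magnetization field. This is the random bond Ising model on the Nishimori line [21]. The window (2) surrounds its mean-field multicritical point.

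Cubic replica field theories were introduced for spin glass transitions in [15, 7], and were studied at this point in [20] by expansion in $6-d$. Theorems 1 and 2 construct the theory on the torus in dimensions one, two and three. In units where the stiffness and the cubic coupling are one, the torus has side $a^{-3/(6-d)}$. Both this side and the mass parameter are arbitrary.

### 1.2. Outline of approach

Band matrices have no rotational invariance, so the spherical integral and the tridiagonal model are not available. We compare systems of different sizes instead.

Keep each site with probability $n/N$, and adjust the signal strength and the band width so that $a$ and $b$ stay fixed. The derivative of a correlation function in $\log n$ has three parts. They come from adding spins, changing the couplings and rescaling the field. A cavity expansion shows that their quadratic and cubic terms cancel.

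In dimension three the quartic terms are of order one. They depend on the field at the scale of the band width, and we show that they decouple from macroscopic observables. Their net contribution is therefore the same as for the observable $1$, and so is negligible.

The derivative is then summable, which allows us to reduce $n$ to a large constant. At fixed $n$ the diluted model has an obvious limit as $N\to\infty$. The moment bounds needed along the way come from a comparison with percolation.

### 1.3. Related work

For the spherical Sherrington–Kirkpatrick (SK) model, the fluctuations of the free energy on either side of the transition were found by Baik and Lee [5]. The critical window was treated by Landon [19] and in [17], the latter using [16]. For Ising spins, Du and Huang obtained the critical CLT [10] and the limiting overlap law at the critical temperature [11]. Cheng, Liu, Shao and Xu [8] treated the free energy window. All these results concern fully connected models, and rest on a spherical model and the GOE edge.

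For Kac spin glasses, Franz and Toninelli [13] proved convergence of the free energy to its mean-field value. We know of no earlier interacting continuum limit for the overlap field of a spin glass in finite dimension. The ferromagnetic counterpart is the convergence of the Ising–Kac dynamics to $\Phi^4$ [22, 14]. The scale $L^{5/6}$ in $d=1$ is the one at which Sodin [24] found the transition at the spectral edge of band matrices. Related scalings occur for spatial epidemics [18].

Several tools are borrowed. Lemma 6 is a form of the information percolation bound of Abbe and Boix-Adserà [1] and Polyanskiy and Wu [23]. The tree graph bounds are those of Aizenman and Newman [3]. The cavity expansion follows Talagrand [25]. The idea that a change of scale can be absorbed by a change of field variables is familiar from the renormalization group [26].

*Remark.* We do not treat centered couplings (the Edwards–Anderson model), dimensions four and five, or infinite volume. We also do not claim that (4) alone determines the limit.

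### 1.4. Organization and some notation

Section 2 introduces the diluted model and deduces Theorem 1 from two propositions, which are proved in Section 3. Section 4 proves the field equation. Section 5 proves the rest of Theorem 2 and Corollary 3.

Brackets $\langle\cdot\rangle$ denote posterior averages. For functions on $\Lambda$, the symbol $\int$ means the average over $\Lambda$. Norms and the inner product $(\cdot,\cdot)$ refer to this average, and kernels act by convolution. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\kappa$, on the constant $C_0$ below and on the degrees of the monomials involved.

## 2. Dilution: convergence of the overlaps

Fix $C_0$, and assume $|b|\le C_0$ and $a\ge1/C_0$. Let $n$ be a real number with $n_0\le n\le N$, where $n_0$ is a large constant. Put

$$
\epsilon=n^{-1/6},\qquad \tau=b\epsilon^2,\qquad w=\sqrt a\,\epsilon,\qquad K(x)=\frac{1+\tau}{w^d}\sum_{z\in\mathbb Z^d}\kappa\Big(\frac{x+z}{w}\Big).
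$$

Let $\eta_u$ be independent Bernoulli variables with mean $p=n/N$, and call $u$ occupied if $\eta_u=1$. We observe $\eta$, and $Y_{uv}$ for occupied pairs, now with $s_{uv}=K(u-v)/n$. In this section and the next two, the field under $\nu$ is

$$
\phi^e(h)=n^{-2/3}\sum_u\eta_u h(u)\,\sigma_u^e .
$$

Here $\nu=\nu_{N,n}$ denotes expectation over $\eta$, the data and the replicas. By Bayes' rule, $\sigma^0,\sigma^1,\dots$ are exchangeable. The case $n=N$ is model (1).

Let $\nu^0_u$ and $\nu_u^1$ be $\nu$ conditioned on $\eta_u=0$ and $\eta_u=1$. Let $\nu_{u,\theta}$ be $\nu_u^1$ with every $s_{uv}$ at the site $u$ multiplied by $\theta\in[0,1]$. For $r\in[\epsilon,1]$ put

$$
\|h\|_{(r)}=\|h\|_1+r^3\|h\|_\infty .
$$

**Proposition 4.** *Under each of $\nu$, $\nu_u^0$ and $\nu_{u,\theta}$, and for all $k\ge1$,*

$$
\|\phi^e(h)\|_{L^k}\le Ck\,r^{-1/2}\|h\|_{(r)} .
$$

**Proposition 5.** *Let $f=\prod_{\alpha=1}^k\phi^{e_\alpha}(g_\alpha)$ with $\|g_\alpha\|_{C^2}\le1$. Suppose that $a\le C_0$, or that all $g_\alpha$ are constant. Then, with $N$, $a$ and $b$ fixed,*

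$$
\Big|\frac{d}{d\log n}\,\nu_{N,n}(f)\Big|\lesssim n^{-1/120}.
$$

*Replacing $\kappa$ by another admissible profile changes $\nu_{N,n}(f)$ by $O(n^{-1/120})$.*

*Proof of Theorem 1.* Apply Proposition 5 with $a_N=N^{1/3}(W/L)^2$ and $b_N=N^{1/3}(\lambda-1)$. Integration gives

$$
\nu_{N,N}(f)=\nu_{N,n}(f)+O(n^{-1/120}).\tag{5}
$$

Fix $n$ and let $N\to\infty$. The occupied set converges to a Poisson process of intensity $n$ on $\mathbb T$. The kernel $K$ converges uniformly, to the constant $1+\tau$ if $a=\infty$. Given $j$ occupied sites, the conditional expectation of $f$ is a continuous function of their positions and couplings, and is $O(j^k)$. Hence $\nu_{N,n}(f)$ converges.

Since $n$ is arbitrary, (5) shows that $\nu_{N,N}(f)$ converges. The limit does not depend on the sequences $a_N,b_N$, and by the last part of Proposition 5 it does not depend on $\kappa$.

For constant $g_\alpha$, the bound (5) is uniform in large $a$. Letting $a\to\infty$ at fixed $N$ extends it to flat variances, which lead to the same Poisson model as $a=\infty$.

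Proposition 4 with $r=1$ gives uniform exponential moments, so the moments determine the limit law. It also bounds all Fourier coefficients of $\phi^e_N$ in $L^2$. Thus $\phi_N^e$ is bounded in $L^2(H^{-7/4})$ and is tight in $H^{-2}$. ∎

## 3. Proofs for the diluted model

### 3.1. Preliminaries

*Kernels.* Write $\hat\kappa(\xi)=\psi(|\xi|^2)$. Then $\psi$ is entire, $\psi(z)=1-z+O(z^2)$, and $|\psi(z)|<1$ for $z>0$. The Fourier coefficients of $K$ are $(1+\tau)\psi(w^2|\xi|^2)$, for $\xi\in2\pi\mathbb Z^d$.

Call a kernel $\mu$ *regular* if $\hat\mu(\xi)=B(w^2|\xi|^2)$, with $B(|\cdot|^2)$ in a fixed bounded set of Schwartz functions. We call $B$ its symbol. We have $wL\gtrsim L^{1/2}$. By Poisson summation, the Fourier coefficients and convolutions of regular kernels computed on $\Lambda$ and on $\mathbb T$ therefore differ by $O(N^{-C})$ for every $C$. We drop these errors without comment. A regular kernel satisfies

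$$
\|\mu\|_{(\epsilon)}\lesssim1,\qquad \mu g=\hat\mu(0)g+O(w^2\|\nabla^2g\|_\infty).\tag{6}
$$

Since $\sum_\xi|\hat\kappa(w\xi)|^q\lesssim1+(w\sqrt q)^{-d}$ and $d\le3$, the convolution powers of $K$ satisfy

$$
\|K^q\|_1\lesssim1,\qquad\|K^q\|_\infty\lesssim(\epsilon\sqrt q)^{-3}\qquad(1\le q\le2\epsilon^{-2}).\tag{7}
$$

*Replica sums.* Suppose that some replica indices in an expectation are summed over $\{0,\dots,x-1\}$, while the others are fixed and less than $m$. By exchangeability, the result is a polynomial in $x$ for $x\ge m$. **From now on, every sum over replica indices denotes the value of this polynomial at $x=1$.**

Such a sum is a fixed finite linear combination of its summands. The usual rules for finite sums remain valid, since they are polynomial identities. Formula (3) is an instance, and

$$
\sum_e1=\binom12=0.\tag{8}
$$

The reason for the convention is the identity

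$$
\frac{\partial}{\partial s_{uv}}\nu(F)=\sum_e\nu\big[F\,\eta_u\eta_v\,\sigma_u^e\sigma_v^e\big],\tag{9}
$$

valid for any function $F$ of $\eta$ and of $m$ replicas. To check it, condition on $\eta$ and take independent Brownian motions $B_{uv}$. Put

$$
\omega(\sigma)=\exp\sum_{\{u,v\}}\eta_u\eta_v\big(B_{uv}(s_{uv})\sigma_u\sigma_v-s_{uv}/2\big),
$$

and let $\mathcal Z$ be the uniform average of $\omega$. Then $\nu(F)$ is the expectation of $\mathcal Z^{1-m}F\prod_{i<m}\omega(\sigma^i)$ over $B$ and independent uniform $\sigma^i$. Itô's formula gives (9), with coefficient $1$ for each pair within $\{0,\dots,m-1\}$, coefficient $1-m$ for each pair $\{i,m\}$, and coefficient $\binom{1-m}2$ for $\{m,m+1\}$. These are the coefficients prescribed by the convention.

*Sizes.* A factor $\phi^e(h)$ *has scale* $r$ if $\|h\|_{(r)}\lesssim1$. If a monomial $F$ has factors of scales $r_\alpha$, put $[F]=\prod_\alpha r_\alpha^{-1/2}$. Proposition 4 and Hölder's inequality bound each $L^k$ norm of $F$ by a constant times $[F]$.

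We regard $\phi^e$ as the function $\phi^e(u)=\epsilon^{-2}p^{-1}\eta_u\sigma_u^e$ on $\Lambda$, and put

$$
\Phi^e=K\phi^e,\qquad\varrho=\epsilon^{3/2}.
$$

Then $\Phi^e(u)$ has scale $\epsilon$, and $n\varrho^4=1$.

### 3.2. Step one: moment bounds

Open each pair of occupied sites independently with probability $1-e^{-s_{uv}}$. Let $\mathcal C_u$ be the cluster of an occupied site $u$, and write $h(\mathcal C)=\sum_{v\in\mathcal C}h(v)$. We use the BK inequality [6]: under a finite product of Bernoulli measures, the probability that increasing events occur disjointly is at most the product of their probabilities.

**Lemma 6.** *Fix $\eta$ and a list $u_1,\dots,u_k$ of occupied sites, with repetitions allowed. Then $\mathbf E\langle\sigma_{u_1}\cdots\sigma_{u_k}\rangle^2$ is at most the probability that every cluster contains an even number of entries of the list.*

*Proof.* Put $X=\sigma_{u_1}\cdots\sigma_{u_k}$. Fix a pair $\{u,v\}$, and allow arbitrary observations of the other pairs. Let $V(s)=\mathbf E\langle X\rangle^2$ when $s_{uv}=s$. Let $V(\infty)$ be the value when $\sigma^0_u\sigma^0_v$ is revealed.

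Write $c_s$ for the posterior covariance of $X$ and $\sigma_u\sigma_v$. The filtering equation gives $V'(s)=\mathbf Ec_s^2$. Since any function of $\sigma_u\sigma_v$ is affine,

$$
V(\infty)-V(s)=\mathbf E\frac{c_s^2}{1-\langle\sigma_u\sigma_v\rangle^2}\ge V'(s),
$$

where $0/0=0$. Hence $V(s)\le e^{-s}V(0)+(1-e^{-s})V(\infty)$.

Apply this to each pair in turn. At the end we know the products $\sigma^0_u\sigma_v^0$ on the open pairs and nothing else. Then $\langle X\rangle^2$ is the indicator of the stated event. ∎

Define the convolution operator $\mathcal Gh(u)=\epsilon^2\,\mathbf E[h(\mathcal C_u)\mid\eta_u=1]$.

**Lemma 7.** *For $h\ge0$ and $r\in[\epsilon,1]$, we have $\|\mathcal Gh\|_2+r\|\mathcal Gh\|_\infty\lesssim\|h\|_{(r)}$.*

*Proof.* Condition on $\eta_o=1$, and write $\mathcal C=\mathcal C_o$ and $\chi=\mathbf E|\mathcal C|$. We first show that $\chi\lesssim\epsilon^{-2}$. Choose $C_1\ge1$ with $\int K\le\lambda_+:=1+C_1\epsilon^2$.

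A site $v\ne o$ lies in $\mathcal C$ exactly when it is occupied and has an open pair to the cluster of $o$ formed without $v$. That cluster is contained in $\mathcal C$. By Jensen's inequality in $v$,

$$
\chi-1\le p\sum_v\mathbf E\Big[1-e^{-\sum_{u\in\mathcal C}K(u-v)/n}\Big]\le n\,\mathbf E\big[1-e^{-\lambda_+|\mathcal C|/n}\big].
$$

Since $1-e^{-y}\le y-\frac13\min(y^2,y)$ for $y\ge0$, it follows that

$$
\mathbf E\min(|\mathcal C|^2/n,\,|\mathcal C|)\le3(1+C_1\epsilon^2\chi).
$$

Take $k_0=6C_1\epsilon^{-4}\le n$. Splitting according to whether $|\mathcal C|\le k_0$ gives

$$
\chi\le\mathbf E\min(|\mathcal C|,k_0)+3n/k_0+\chi/2 .
$$

When $\mathcal C$ is explored from $u$, each new site $v$ joins with conditional probability at most $p(1-e^{-s_{uv}})\le1-e^{-ps_{uv}}$, independently. So $|\mathcal C|$ is dominated by the total progeny of a Poisson$(\lambda_+)$ branching process, whose tail at $k$ is $O(k^{-1/2}+\epsilon^2)$. Thus $\mathbf E\min(|\mathcal C|,k_0)\lesssim\epsilon^{-2}$, and $\chi\lesssim\epsilon^{-2}$.

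Now let $J=\lceil\epsilon^{-2}\rceil$. Separate the first $J$ steps of a connecting path. The BK inequality gives

$$
\mathcal Gh\le\epsilon^2\sum_{0\le q<J}K^qh+K^J\mathcal Gh .
$$

By (7), the last term is uniformly $O(\|\mathcal Gh\|_1)=O(\epsilon^2\chi\|h\|_1)$. Take $\|h\|_{(r)}=1$. Then (7) also gives

$$
\|K^qh\|_\infty\lesssim\max(r,\epsilon\sqrt q)^{-3},\qquad\|K^qh\|_2\lesssim\max(r,\epsilon\sqrt q)^{-3/2}.
$$

After summing over $q<J$ and multiplying by $\epsilon^2$, these are $O(r^{-1})$ and $O(1)$. ∎

*Proof of Proposition 4.* Lemma 6 allows us to bound even moments by those of $\epsilon^4\sum_{\mathcal C}\pm|h|(\mathcal C)$, with independent uniform signs. So assume $h\ge0$ and $\|h\|_{(r)}=1$.

If $v_1,\dots,v_k\in\mathcal C_u$, a spanning tree of the cluster contains a binary tree of paths from the root $u$ to the leaves $v_1,\dots,v_k$. Paths may have length zero. There are $(2k-3)!!$ possible shapes, each with $2k-1$ paths. Charge each site other than $u$ to the path that enters it. The paths then occur disjointly.

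By BK, $\mathbf E[h(\mathcal C_u)^k\mid\eta_u=1]$ is at most a sum over shapes. Each term is formed by placing $h$ at the leaves, applying $\epsilon^{-2}\mathcal G$ along each path, and multiplying at each branch point. Lemma 7 gives

$$
\|(\mathcal Gh_1)(\mathcal Gh_2)\|_{(r)}\lesssim\|h_1\|_{(r)}\|h_2\|_{(r)} .
$$

Induction over the tree therefore yields

$$
\mathbf E\big[(\epsilon^4h(\mathcal C_u))^k\mid\eta_u=1\big]\le C^kk!\,\epsilon^2r^{-1}.\tag{10}
$$

For $k\ge2$ it follows that

$$
\mathbf E\sum_{\mathcal C}(\epsilon^4h(\mathcal C))^k=n\epsilon^4\int h(u)\,\mathbf E\big[(\epsilon^4h(\mathcal C_u))^{k-1}\mid\eta_u=1\big]\le C^kk!\,r^{-1}.
$$

Expand $\nu(\phi^e(h)^{2k})$ and group the $2k$ sites by cluster. Distinct clusters occur disjointly, so

$$
\nu(\phi^e(h)^{2k})\le\sum_\pi\prod_{B\in\pi}C^{|B|}|B|!\,r^{-1}\le(2C)^{2k}(2k)!\,r^{-k},
$$

where $\pi$ runs over partitions of $\{1,\dots,2k\}$ into even blocks.

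The percolation bound decreases when a site is removed or a coupling is lowered. This covers $\nu_u^0$. Under $\nu_{u,\theta}$, separate the cluster of $u$ by Minkowski's inequality and bound it by (10). The other clusters are among those of the configuration with $u$ vacant. ∎

### 3.3. Step two: the cavity expansion

Fix a site $u$. For each pair $e$, define the operator

$$
T^e=\epsilon^2\Phi^e(u)+\epsilon^4\partial^e_u .
$$

In a product of these operators applied to a monomial $F$, the derivatives act on $F$ only. We write $(T^2)^{ij}=\sum_{l\ne i,j}T^{il}T^{lj}$.

Multiplication by $\epsilon^2\Phi^e(u)$ changes the size by the factor $\varrho$. Applying $\epsilon^4\partial_u^e$ to a factor of scale $r$ changes it by $O(\epsilon^4r^{-5/2})$, which is $O(\varrho)$. So each $T$ costs at most $\varrho$.

**Lemma 8.** *There are homogeneous polynomials $P_4$ and $P_3^e$, of degrees four and three, such that for every monomial $F$,*

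$$
(\nu_u^1-\nu_u^0)(F)=\nu_u^0\Big[\Big(\tfrac12\sum_eT^eT^e+\tfrac13\sum_eT^e(T^2)^e+P_4(T)\Big)F\Big]+O(\varrho^5[F]),\tag{11}
$$

$$
\epsilon^2\nu[\phi^e(u)F]=\nu_u^0\Big[\big(T^e+(T^2)^e+P_3^e(T)\big)F\Big]+O(\varrho^4[F]).\tag{12}
$$

*Proof.* Let $R^e=\sum_{v\ne u}s_{uv}\eta_v\sigma_v^e$. By (9), each $\theta$-derivative of $\nu_{u,\theta}$ inserts a factor $\sum_e\sigma_u^eR^e$. Proposition 4 bounds each such factor by $O(\varrho)$, uniformly in $\theta$.

At $\theta=0$, the spins $\sigma_u^i$ are independent uniform signs. They are independent of the rest of the system, which has law $\nu_u^0$, and under that law $R^e=\epsilon^2\Phi^e(u)$. Occupying $u$ adds $\epsilon^4h(u)\sigma_u^e$ to $\phi^e(h)$. It thus applies $\exp(\epsilon^4\sum_e\sigma_u^e\partial_u^e)$ to $F$.

Taylor's formula now expands $\nu_u^1(F)$ as the series for $\nu_u^0[\exp(\sum_e\sigma_u^eT^e)F]$, averaged over the signs. The remainder after order $k$ is $O(\varrho^{k+1}[F])$. A product of the $\sigma^e_u$ has nonzero mean exactly when every replica occurs an even number of times. At orders two and three, this leaves doubled pairs and triangles, which gives (11).

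For (12), use $\epsilon^2\nu[\phi^e(u)F]=\nu_u^1[\sigma_u^eF]$ and expand in the same way. ∎

In particular,

$$
\nu(F)-\nu_u^0(F)=p\,(\nu_u^1-\nu_u^0)(F)=O(\varrho^2[F]).\tag{13}
$$

**Lemma 9.** *If all factors of $F$ have scales at least $r$, then for every $h$,*

$$
\begin{aligned}
\nu\big[\phi^e((1-K)h)\,F\big]={}&\epsilon^2\int h(u)\,\nu\big[\partial_u^eF+(\Phi^2)^e(u)F\big]\\
&+O\Big(\epsilon^2\|h\|_1\big(\epsilon^{1/2}+\epsilon^{3/2}r^{-5/2}\big)[F]\Big).
\end{aligned}
$$

*Proof.* By (12) and (13),

$$
\epsilon^2\nu[\phi^e(u)F]=\nu[(T^e+(T^2)^e)F]+O(\varrho^3[F]).
$$

The terms of $(T^2)^eF$ that contain a derivative are $O(\varrho\,\epsilon^4r^{-5/2}[F])$. Divide by $\epsilon^2$, move $\Phi^e(u)$ to the left side, and integrate against $h$. ∎

### 3.4. Step three: decoupling of scales

**Lemma 10.** *Let $f$ be a monomial whose factors have scale $1$. Let $F$ have at most four factors, all of scale $\epsilon$. Then*

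$$
|\nu(fF)-\nu(f)\nu(F)|\lesssim\epsilon^{1/20}[F].
$$

*Proof.* Write $D(F)=|\nu(fF)-\nu(f)\nu(F)|/[F]$, so that $D(1)=0$. Let $F=\phi^e(h)F'$. For an integer $1\le J\le\epsilon^{-2}$, decompose

$$
h=K^Jh+(1-K)h',\qquad h'=\sum_{0\le q<J}K^qh,\qquad\|h'\|_1\lesssim J .
$$

By (7), $\phi^e(K^Jh)$ has scale $\epsilon\sqrt J$. It contributes $O(J^{-1/4})$ to $D(F)$.

For the other part, apply Lemma 9 to $fF'$ and to $F'$. The term $\Phi^2$, the error term and the derivatives of $f$ contribute $O(J\epsilon^{3/2})$. A derivative of a factor $\phi^e(h_1)$ of $F'$ gives the number $\epsilon^2(h',h_1)=O(J\epsilon^{-1})$, the same in both expectations. It leaves a monomial $F''$ with two factors fewer than $F$, and $[F'']=\epsilon[F]$. Hence

$$
D(F)\lesssim J^{-1/4}+J\epsilon^{3/2}+J\max D(F'').
$$

If $F$ has at most two factors, the last term vanishes, and $J\asymp\epsilon^{-1}$ gives $D(F)\lesssim\epsilon^{1/4}$. For three or four factors, take $J\asymp\epsilon^{-1/5}$. ∎

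### 3.5. Step four: proof of Proposition 5

Let $f$ be as in the proposition, of degree $k$. Write $X\simeq X'$ if

$$
X-X'=c\,\nu(f)+O(\epsilon^{1/20})
$$

for a number $c$ that does not depend on $f$. Throughout, $f$ ranges over monomials in a fixed finite set of replicas, including $f=1$.

Consider a term

$$
n\,\nu_u^0[P(T)(fG)],
$$

where $G$ is a product of $j$ factors $\epsilon^2\phi^e(h)$ of scale $\epsilon$, and $P$ is homogeneous of degree $l$. Call $j+l$ its *order*. The term is $O(\varrho^{j+l-4})$, and each derivative that falls on $f$ gains a further factor $\epsilon^4/\varrho=\epsilon^{5/2}$. This gives three rules.

(R1) *Terms of order at least four are $\simeq0$.* Above order four they are $O(\varrho)$. At order four, discard the derivatives of $f$ and replace $\nu_u^0$ by $\nu$, using (13). What remains is a combination of expressions $\nu(fF)/[F]$, with bounded coefficients independent of $f$. Lemma 10 applies to each of them.

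(R2) *At order three, derivatives of $f$ may be discarded.* They contribute $O(\epsilon)$.

(R3) *If $G$ has at least two factors, then $n\nu_u^0(fG)\simeq n\nu(fG)$.* By (13) and (11), the difference consists of terms of order at least four.

For a regular kernel $\mu$, define

$$
\mathcal Q(\mu)=\epsilon^{-2}\sum_e\nu\big[f\,(\phi^e,\mu\phi^e)\big],\qquad\mathcal V(\mu)=\frac13\sum_e\nu\big[f\,(\mu\phi^e,(\Phi^2)^e)\big].
$$

By (6), (13) and Proposition 4,

$$
\sum_e\int\nu_u^0\big[(\mu\phi^e)(u)\,\partial_u^ef\big]=k\hat\mu(0)\,\nu(f)+O(\epsilon^2).\tag{14}
$$

Indeed, with $\nu$ in place of $\nu_u^0$, the left side replaces one $g_\alpha$ at a time by $\mu g_\alpha$. This is the only place where we use the assumption that $a\le C_0$ or the $g_\alpha$ are constant.

**Lemma 11.** *For regular $\mu$,*

$$
\mathcal Q(\mu(1-K))\simeq3\mathcal V(\mu)+k\hat\mu(0)\nu(f),\qquad\mathcal V(\mu(1-K))\simeq0.\tag{15}
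$$

*Proof.* With $G=\epsilon^2(\mu\phi^e)(u)$,

$$
\mathcal Q(\mu(1-K))=n\sum_e\int\nu\big[\epsilon^2(\phi^e-\Phi^e)(u)\,fG\big].
$$

Apply (12) to $fG$. The term $T^e$ has three parts. Its multiplicative part cancels $\Phi^e$, by (R3). Its derivative on $f$ gives (14). Its derivative on $G$ gives $\mu(0)\nu_u^0(f)$, whose sum over $e$ vanishes by (8).

The derivatives in $(T^2)^e$ involve pairs other than $e$, so they annihilate $G$. By (R2) and (R3), this term gives $3\mathcal V(\mu)$. The remaining terms are covered by (R1).

For the second identity, take $e=\{i,j\}$ and $G=\epsilon^4\Phi^{il}(v)\Phi^{lj}(v)$. Then

$$
3\mathcal V(\mu(1-K))=n\sum_e\sum_{l\ne i,j}\int_u\int_v\mu(u-v)\,\nu\big[\epsilon^2(\phi^e-\Phi^e)(u)\,fG\big].
$$

Apply (12) again. The multiplicative part of $T^e$ cancels $\Phi^e$. Its derivative annihilates $G$, and is negligible on $f$ by (R2). All other terms have order at least four. ∎

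Call a kernel $M$ *negligible* if its symbol has the form

$$
B_0(1-\psi)^2+\tau B_1(1-\psi)+\tau^2B_2\psi
$$

with regular symbols $B_0,B_1,B_2$. We claim that then

$$
\mathcal Q(M)\simeq0.\tag{16}
$$

The symbol of $1-K$ is $1-\psi-\tau\psi$. So we can write

$$
M=\big(\mu_0(1-K)+\tau\mu_1\big)(1-K)+\tau^2\mu_2K
$$

with regular $\mu_0,\mu_1,\mu_2$. Apply the first identity of (15) to $\mu=\mu_0(1-K)+\tau\mu_1$, for which $\hat\mu(0)=O(\epsilon^2)$. The second identity handles $\mathcal V(\mu_0(1-K))$. Proposition 4 gives $\tau\mathcal V(\mu_1)=O(\epsilon^{1/2})$ and $\tau^2\mathcal Q(\mu_2K)=O(\epsilon)$. This proves (16).

We now differentiate in $t=\log n$, writing a dot for $d/dt$. There are three contributions.

*Adding spins.* The change in $p$ contributes $n\int(\nu_u^1-\nu_u^0)(f)$. By (11), (14) and (R1)–(R3), this is

$$
\simeq\tfrac12\mathcal Q(K^2)+k\nu(f)+\mathcal V(K).
$$

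Here the term with two derivatives on $f$ is $O(\epsilon^2)$.

*Changing the couplings.* Since $\dot s_{uv}=(\dot K-K)(u-v)/n$, formula (9) gives $\frac12\mathcal Q(\dot K-K)$. The diagonal terms $u=v$ may be included because of (8).

*Rescaling the field.* The factors $n^{-2/3}$ contribute $-\frac23k\nu(f)$.

Put $M=\dot K-\frac13K(1-K)$ and add the three contributions:

$$
\frac d{dt}\nu(f)\simeq\tfrac12\mathcal Q(M)-\tfrac13\mathcal Q(K(1-K))+\mathcal V(K)+\tfrac13k\nu(f)\simeq\tfrac12\mathcal Q(M).
$$

The last step is (15) with $\mu=K$.

Both $\tau$ and $w^2$ are proportional to $e^{-t/3}$. Hence the symbol of $-3M$ is

$$
\big[z\psi'+\psi(1-\psi)\big]+\tau\big[z\psi'+2\psi(1-\psi)\big]-\tau^2\psi^2 .
$$

The first bracket vanishes to second order at $z=0$, and the second vanishes to first order. The function $1-\psi$ has a simple zero at $0$ and is bounded away from zero on $[z_0,\infty)$ for each $z_0>0$. So $M$ is negligible, and (16) yields

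$$
\frac d{dt}\nu(f)=c\,\nu(f)+O(\epsilon^{1/20}).
$$

Taking $f=1$ shows that $c=O(\epsilon^{1/20})$. Since $\nu(f)=O(1)$ and $\epsilon^{1/20}=n^{-1/120}$, the first assertion follows.

For the second assertion, interpolate linearly between two profiles, with parameter $\theta$. By (9), $\partial_\theta\nu(f)=\frac12\mathcal Q(\partial_\theta K)$. The two profiles have the same mass and variance, so the symbol of $\partial_\theta K$ vanishes to second order at $0$. This kernel is negligible, uniformly in $\theta$, and we conclude as before. ∎

## 4. The field equation

In this section $a<\infty$, and we take $a_N=a$ and $b_N=b$. For smooth $g$, Taylor's formula gives $\epsilon^{-2}(1-K)g=Ag+O(\epsilon^2)$. Lemma 9 with $r=1$ therefore yields

$$
\nu[f\,\phi^e(Ag)]=\int g(u)\,\nu\big[\partial_u^ef+f\,(\Phi^2)^e(u)\big]+O(\epsilon^{1/2}).\tag{17}
$$

To pass to the limit, we must replace $\Phi$ by a field smoothed on a much larger scale. Define

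$$
r_0=\epsilon,\qquad r_{q+1}=r_q^{8/9},\qquad J_q=\lceil r_q^2/\epsilon^2\rceil,\qquad\Phi_q=K^{J_q}\phi .
$$

By (7), $\Phi_q^e(u)$ has scale $r_q$. For distinct $i,j,l$, put $X_q=\Phi_q^{il}(u)\Phi_q^{lj}(u)$.

**Lemma 12.** *For each fixed $q$, uniformly in $u$, we have $|\nu[f(X_0-X_q)]|\lesssim r_q^{1/6}$.*

*Proof.* We prove by induction on $q$ that

$$
|\nu[FX_0]|\lesssim r_q^{-9/8}[F]\tag{18}
$$

for all $u,i,j,l$ and all monomials $F$ whose factors have scales at least $r_q$. For $q=0$ this follows from Proposition 4.

Assume (18) for $q$, and let the factors of $F$ have scales at least $\rho\ge r_{q+1}$. Write

$$
X_q-X_{q+1}=(\Phi_q-\Phi_{q+1})^{il}\,\Phi_q^{lj}+\Phi_{q+1}^{il}\,(\Phi_q-\Phi_{q+1})^{lj}.
$$

Telescoping the powers of $K$ shows that $(\Phi_q-\Phi_{q+1})(u)=\phi((1-K)h)$, with $\epsilon^2\|h\|_1\lesssim r_{q+1}^2$.

For the first product, apply Lemma 9 to $F'=F\,\Phi_q^{lj}(u)$, which has size $r_q^{-1/2}[F]$. The derivative $\partial^{il}$ acts only on $F$, and costs $\rho^{-5/2}$. The term containing $\Phi^2$ costs $r_q^{-9/8}$, by (18). The error term costs at most $r_q^{-1}$. The second product is treated in the same way. Since $r_q=r_{q+1}^{9/8}$,

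$$
\begin{aligned}
|\nu[F(X_q-X_{q+1})]|&\lesssim r_{q+1}^2\,r_q^{-1/2}\big(\rho^{-5/2}+r_q^{-9/8}\big)[F]\\
&=\big(r_{q+1}^{23/16}\rho^{-5/2}+r_{q+1}^{11/64}\big)[F].
\end{aligned}\tag{19}
$$

Take $\rho=r_{q+1}$ and sum (19) over the indices $0,\dots,q$. The sum is $O(\rho^{-17/16}[F])$. Also $|\nu[FX_{q+1}]|\lesssim\rho^{-1}[F]$. This proves (18) for $q+1$.

Finally, sum (19) with $F=f$ and $\rho=1$, and note that $11/64>1/6$. ∎

*Proof of Theorem 2(i).* Fix a large integer $q$. Given a small $r>0$, choose $n$ so that $r_q=r$. Then $\epsilon=r^{(9/8)^q}$.

Let $G_r$ be the kernel of $e^{-r^2A}$. Comparing Fourier coefficients gives

$$
\|K^{J_q}-G_r\|_\infty\lesssim\epsilon^2r^{-C},\qquad\|G_r\|_{C^2}\lesssim r^{-C},
$$

with $C$ independent of $q$. By Lemma 12 and Proposition 4, we may replace $\Phi$ by $G_r\phi$ in (17), with error $O(r^{1/6}+\epsilon^2r^{-C'})$.

All remaining terms are correlation functions with smooth test functions. By (5) and homogeneity, replacing $\nu_{N,n}$ by $\nu_{N,N}$ costs $O(\epsilon^{1/20}r^{-C'})$, again with $C'$ independent of $q$. Take $q$ so large that these errors are $O(r^{1/6})$.

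Now let $N\to\infty$, using Theorem 1. The integrands are equicontinuous in $u$, so the averages over $\Lambda$ converge to integrals. We obtain (4), with $e^{-r^2A}\phi$ in place of $\phi_\delta$ and with error $O(r^{1/6})$. Since $e^{-r^2A}=e^{br^2}e^{ar^2\Delta}$, letting $r\to0$ completes the proof. ∎

## 5. Non-Gaussianity and the Bayes estimator

By exchangeability, we may regard all replicas as posterior samples. View test functions as diagonal matrices. Averaging over the replicas gives, for $k\ge2$,

$$
\big\langle\phi_N^{01}(g_1)\,\phi_N^{12}(g_2)\cdots\phi_N^{k-1,0}(g_k)\big\rangle=\operatorname{tr}(g_1\Gamma g_2\Gamma\cdots g_k\Gamma).\tag{20}
$$

The matrix $\Gamma$ is positive semidefinite. By Proposition 4, $\operatorname{tr}\Gamma^2$ has bounded moments of every order.

*Proof of Theorem 2(ii).* Flipping all spins of one replica shows that the fields are centered. Suppose that $\phi^{01}(g)=0$ almost surely. Then (4) with $f=\phi^{01}(g)$ and $e=\{0,1\}$ reads $0=\int g^2$. This proves nondegeneracy.

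By (20), the three-point function in the statement is $\lim\mathbf E\operatorname{tr}\Gamma^3\ge0$. Suppose that it is zero. Apply (4) with $g=1$, $e=\{0,1\}$ and $f=\phi^{02}(1)\phi^{12}(1)$. The left side is $-b$ times the three-point function, and $\partial^e_xf=0$. With $g_\xi(x)=e^{\mathrm i\xi\cdot x}$, formula (3) gives

$$
0=\lim_{\delta\downarrow0}\sum_\xi e^{-2\delta|\xi|^2}(\alpha_\xi-2\beta_\xi),\tag{21}
$$

where

$$
\alpha_\xi=\mathbf E[f\,\phi^{02}(g_\xi)\phi^{21}(\bar g_\xi)],\qquad\beta_\xi=\mathbf E[f\,\phi^{03}(g_\xi)\phi^{31}(\bar g_\xi)].
$$

By (20), $\beta_\xi=\lim\mathbf E\operatorname{tr}(\Gamma^3\bar g_\xi\Gamma g_\xi)$. This trace is at most $\|\Gamma\|\operatorname{tr}\Gamma^3$ in absolute value. It tends to zero in probability and has bounded moments, so $\beta_\xi=0$.

Averaging over replicas $0$ and $1$ gives

$$
\alpha_\xi=\lim\mathbf E\big\langle|N^{-2/3}\sigma^\top\Gamma g_\xi\sigma|^2\big\rangle\ge0 .
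$$

By Jensen's inequality,

$$
\alpha_0\ge\lim(\mathbf E\operatorname{tr}\Gamma^2)^2=\big(\mathbf E\,\phi^{01}(1)^2\big)^2>0 .
$$

This contradicts (21). A centered Gaussian array has vanishing third moments, so the array is not Gaussian. ∎

*Proof of Corollary 3.* Take $g_1=\dots=g_k=1$ in (20), and average the product over $q$ disjoint sets of replicas. The result approximates $\operatorname{tr}\Gamma^k$ in $L^2$ with error $O(q^{-1/2})$, uniformly in $N$. Theorem 1 therefore gives joint convergence in law of $(\operatorname{tr}\Gamma^k)_{k\ge2}$.

These traces are the moments of the measure $\sum_j\gamma_j^2\delta_{\gamma_j}$, which is supported in $[0,(\operatorname{tr}\Gamma^2)^{1/2}]$. So this measure converges in law, and hence so do the ordered eigenvalues.

The supremum in the corollary equals $N^{-1/3}\mathbf E\gamma_1$. The means converge because $\gamma_1^2\le\operatorname{tr}\Gamma^2$. Their limit is positive because $\operatorname{tr}\Gamma^3\le\gamma_1\operatorname{tr}\Gamma^2$ and, by Theorem 2(ii), $\lim\mathbf E\operatorname{tr}\Gamma^3>0$. ∎
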